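# Spectral gaps, compactness of the resolvent and minimal conductivity for massless Dirac operators with arbitrary potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine whether a magnetic or an electric potential can confine a massless Dirac particle in $\mathbb R^n$. A magnetic potential never makes the resolvent compact, as Helffer, Nourrigat and Wang conjectured. An electric potential can open a spectral gap if and only if $4$ divides $n$. In the plane, no bounded electric potential lowers the conductivity below the free value $e^2/\pi h$. If such a potential is random and stationary, wave packets spread at least diffusively.

## 1. Main results

On the line, the massless Dirac expression $-iu'+Vu$ is governed by the antiderivative $s$ of the real potential $V$. The substitution $u=e^{-is}v$ removes the potential, so the spectrum is the whole real axis and every wave packet escapes. In higher dimensions there is no such substitution, and three problems about the operator $-i\alpha\cdot\nabla+Q$ have remained open.

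The first concerns magnetic potentials. Helffer, Nourrigat and Wang [9] studied the essential spectrum in $\mathbb R^2$ and $\mathbb R^3$ under conditions on the derivatives of the field. They conjectured that the resolvent is never compact; see also [8].

The second is whether an electric potential can open a gap in the spectrum in $\mathbb R^2$ or $\mathbb R^3$. Schmidt [16] excluded gaps for radial potentials. Schmidt and Umeda [17] excluded them for potentials that are, for example, nearly constant on a sequence of large regions, and they left the general case open.

The third concerns transport in the plane. The free operator has conductivity $e^2/\pi h$ at zero energy [11]. Numerical and topological arguments in physics [2, 13] predict that electric disorder never localizes the particle and only raises the conductivity. The closest rigorous results known to us concern other models: random Landau Hamiltonians near special energies [6], and boundary states with an integer invariant [14].

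We settle these problems. Our treatment of the spectrum has two points of contact with Tumanov's work [19] on Sturm–Liouville operators.

- His version of Ismagilov's localization principle [10] decides compactness of the resolvent on segments of fixed length. To disprove compactness one constructs test functions on such segments, with a bound uniform in the potential.
- He uses the Miura map to write a quadratic form as the squared norm of a first-order expression.

We replace segments by balls and use a first-order expression with values in a Clifford algebra, for which a similar identity holds. This expression has a nontrivial kernel whatever the size of the potential, and this kernel supplies the test functions.

The kernel exists for topological reasons, and that mechanism is not ours. The auxiliary operator is of the type studied by Callias [4] and Witten [21]. In the plane it is the vortex operator of Fu and Kane [5], and we use the mod 2 index of [1, 18]. Gromov and Lawson [7] and Vafa and Witten [20] obtained spectral bounds from index theorems. For smooth coefficients, the qualitative Theorem 2 below should also be accessible through Roe's coarse index [15], though we know of no such derivation.

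Let $n\ge2$ and $N=2^{[n/2]}$. Let $\alpha_1,\dots,\alpha_n$ be Hermitian $N\times N$ matrices with $\alpha_j\alpha_k+\alpha_k\alpha_j=2\delta_{jk}$. They generate the full matrix algebra. For odd $n$ their product is a nonzero scalar. For even $n$ the $2^n$ ordered products of distinct $\alpha_j$ form a basis, and
$$\Gamma=i^{n/2}\alpha_1\cdots\alpha_n$$
is a Hermitian involution anticommuting with each $\alpha_j$. Put $D=-i\alpha\cdot\nabla$.

A *potential* is a Hermitian matrix function $Q\in L_{p,loc}(\mathbb R^n)$, where $p=n$ for $n\ge3$ and $p>2$ for $n=2$. Nothing is assumed at infinity. The potential is *magnetic* if $Q=-\alpha\cdot A$ with a real vector field $A$, and *electric* if $Q=V$ is a real scalar function.

We write $\|\cdot\|$ for the $L_2$ norm or the operator norm, $|\cdot|$ for the Hilbert–Schmidt norm of a matrix, and $\|\cdot\|_{S_r}$ for Schatten norms. The positive constants $C$ and $c$ may change from line to line.

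**Statement 1.** *The operator $D+Q$ is essentially self-adjoint on $C_0^\infty(\mathbb R^n;\mathbb C^N)$. Denote its closure by $H$. Multiplication by $\chi\in C_0^\infty$ is bounded from $\mathscr D(H)$ to $W_2^1$. If $Q$ is bounded outside a compact set, then $\mathscr D(H)=W_2^1$.*

**Definition.** A potential $Q$ is *admissible* in each of the following cases:

- (a) $n$ is odd, and $Q$ is arbitrary;
- (b) $n$ is even, and $Q\Gamma=-\Gamma Q$;
- (c) $n\equiv2\pmod4$, and $Q$ is electric.

For a ball $B$ put
$$\mu(Q,B)=\inf\{\|(D+Q)u\|:\ u\in C_0^\infty(B;\mathbb C^N),\ \|u\|=1\}.$$
Let $j_n^2$ be the first Dirichlet eigenvalue of $-\Delta$ in the unit ball.

**Theorem 1.** *For every admissible $Q$ and every ball $B$ of radius $R$,*
$$\mu(Q,B)\le j_n/R.$$
*Equality holds for $Q=0$.*

This estimate proves the Helffer–Nourrigat–Wang conjecture in every dimension. For odd $n$ it determines the whole spectrum.

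**Theorem 2.** *For every magnetic potential, $0\in\sigma_{ess}(H)$, so the resolvent of $H$ is not compact. If $n$ is odd, then $\sigma(H)=\mathbb R$ for every potential $Q$.*

In particular, for every magnetic potential in $\mathbb R^3$ the Pauli operator $H^2$ has spectrum $[0,\infty)$. The Dirac operator $\left(\begin{smallmatrix}m&H\\H&-m\end{smallmatrix}\right)$ with mass $m\ge0$ has spectrum $(-\infty,-m]\cup[m,\infty)$.

Cases (b) and (c) cannot be merged, since magnetic and electric potentials together can make the spectrum discrete in the plane [12]. One may also ask whether the arithmetic condition in (c) is needed. It is.

**Theorem 3.** *If $4\nmid n$, then $\sigma(D+V)=\mathbb R$ for every electric potential $V$. If $4\mid n$, there exist*

- *a real trigonometric polynomial $V$ with $0\notin\sigma(D+V)$;*
- *a real $V\in C^\infty(\mathbb R^n)$ for which $D+V$ has compact resolvent.*

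The four-component massless operator in $\mathbb R^3$ is a direct sum of two operators of our type. Thus Theorem 3 answers the question of [17] in both dimensions.

Now let $n=2$ and let $V$ be bounded. For $E\in\mathbb R$ and $\eta>0$, let $G(x,x')$ be the kernel of $(D+V-E-i\eta)^{-1}$.

**Definition.** The *conductivity* of a bounded set $\Lambda$ of positive area is
$$\varkappa_\Lambda(E,\eta)=\frac{\eta^2}{|\Lambda|}\int_\Lambda dx'\int_{\mathbb R^2}|x-x'|^2\,|G(x,x')|^2\,dx.$$
This is the Kubo–Greenwood conductivity with broadening $\eta$, averaged over the two directions, in units of $e^2/h$. A random potential is *stationary* if its law is invariant under translations by $\mathbb Z^2$.

**Theorem 4.** *For every bounded electric potential in the plane and every disc $B$ of radius $R\ge1$,*
$$\varkappa_B(E,\eta)\ge\frac1\pi-\frac C{\sqrt R},$$
*where $C$ depends only on $\eta$ and a bound for $|V-E|$. If $V$ is stationary and bounded by a nonrandom constant, then*
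$$\mathbb E\,\varkappa_{[0,1]^2}(E,\eta)\ge\frac1\pi\qquad\text{for all }E\in\mathbb R,\ \eta>0.$$
*Equality holds for $V\equiv E$.*

The closest result known to us is the bound of Yu, Herzog-Arbeitman and Bernevig [22] on the quantum metric of periodic bands with a nontrivial $\mathbb Z_2$ invariant. Our proof needs no periodicity. It compares the trace of a self-commutator with an area, in the spirit of Berger and Shaw [3].

**Theorem 5.** *Let $V$ be a stationary electric potential in the plane, bounded by a nonrandom constant. Let $\chi_0$ be the indicator of $[0,1)^2$, and let $\varphi\in C_0^\infty(\mathbb R)$ equal $1$ on an interval $I$. Then*
$$\liminf_{T\to\infty}\ \frac1T\cdot\frac2T\int_0^\infty e^{-2t/T}\,\mathbb E\,\bigl\|\,|x|\,e^{-itH}\varphi(H)\chi_0\bigr\|_{S_2}^2\,dt\ \ge\ \frac{|I|}{\pi^2}.$$

So the time-averaged mean square displacement grows at least linearly, in every energy interval and at every strength of disorder. We make no claim about the spectral type.

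Two lemmas underlie the proofs. To state the first, let $h\ge0$ be a nondecreasing Lipschitz function on $[0,\infty)$, equal to a constant $h_\infty>0$ for large arguments. With $r=|x|$ put
$$X=h(r)\,x/r,\qquad q=|X|^2-\operatorname{div}X=h^2-h'-(n-1)h/r.$$
Thus $q$ is the image of $X$ under the Miura map. On $N\times N$ matrix functions define
$$T_\pm\Psi=H\Psi\pm i\,\Psi\,(\alpha\cdot X),$$
where $H$ acts on each column.

**Lemma 1.** *Let $Q$ be bounded outside a compact set. Then for $\Psi\in W_2^1$*
$$\|T_\pm\Psi\|^2\ge\|H\Psi\|^2+\int q\,|\Psi|^2\,dx.\tag{1}$$
*If $Q$ is admissible, then $\ker T_-\ne\{0\}$. In case (c), $\dim\ker T_-$ is odd.*

**Lemma 2 (localization principle).** *Let $Q$ be any potential and $R>0$. Put $d=\operatorname{dist}(0,\sigma_{ess}(H))\in[0,\infty]$ and $\mu_R=\liminf_{|y|\to\infty}\mu(Q,B(y,R))$. Then*
$$d^2\le\mu_R^2\le d^2+j_n^2/R^2.$$
*In particular, the resolvent of $H$ is compact if and only if $\mu_R=\infty$.*

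Section 2 proves Lemma 1 and Theorem 1. Section 3 proves Lemma 2, Theorem 2 and the first part of Theorem 3. Section 4 treats the conductivity, and Section 5 constructs the examples for $4\mid n$. The Appendix contains the proof of Statement 1 and two lemmas from operator theory.

## 2. The Miura map and the estimate on a ball

**Proof of Lemma 1.** Put $\Phi=\alpha\cdot X$, so that $\Phi^2=h^2$. Take $\Psi\in C_0^\infty$ and expand $\|T_\pm\Psi\|^2$. The potential drops out of the cross term, because $\operatorname{tr}(Q\Psi\Phi\Psi^*)$ is real. Since $X\in W^1_{1,loc}$, we may integrate by parts:
$$\|T_\pm\Psi\|^2=\|H\Psi\|^2+\|h\Psi\|^2\pm\int\sum_{j,k}\partial_jX_k\operatorname{tr}(\alpha_j\Psi\alpha_k\Psi^*)\,dx.$$

The matrix $(\partial_jX_k)$ is symmetric. Its eigenvalues $\nu_j$ equal $h'$ or $h/r$, so they are nonnegative. In an orthonormal eigenbasis the last integrand is $\sum_j\nu_j\operatorname{tr}(\beta_j\Psi\beta_j\Psi^*)$ with unitary $\beta_j$. Its modulus is at most $|\Psi|^2\operatorname{div}X$. This gives (1) on $C_0^\infty$.

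We have $|q-h_\infty^2|\le C/r$, so the quadratic form of $q-h_\infty^2$ is compact on $W_2^1$. Hence (1) extends to $W_2^1$. It also bounds $\|\Psi\|_{W_2^1}^2$ by $C\|T_\pm\Psi\|^2$ plus a compact form. Thus both operators have closed range and finite-dimensional kernel. They are mutually adjoint in $L_2$, so $T_-:W_2^1\to L_2$ is Fredholm with cokernel $\ker T_+$.

Next we compute the kernels for $Q=0$. The right side of (1) is then given by the Miura identity
$$\|\nabla\Psi\|^2+\int q|\Psi|^2dx=\sum_j\|\partial_j\Psi+X_j\Psi\|^2.$$
So an element of either kernel has the form $e^{-w}M$, where $w(x)=\int_0^{|x|}h$ and $M$ is a constant matrix. Moreover
$$T_\pm(e^{-w}M)=ie^{-w}(\Phi M\pm M\Phi).$$
Only scalars commute with all $\alpha_j$. A matrix anticommuting with all $\alpha_j$ is zero for odd $n$, and is a multiple of $\Gamma$ for even $n$. Therefore, for $Q=0$,
$$\ker T_-=\mathbb C\,e^{-w}I,\qquad \ker T_+=\begin{cases}\{0\},&n\text{ odd},\\ \mathbb C\,e^{-w}\Gamma,&n\text{ even}.\end{cases}\tag{2}$$

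The potentials $sQ$, $0\le s\le1$, give a norm continuous path of Fredholm operators. We follow this path in each case.

(a) By (2) the index of $T_-$ is $1$, so its kernel is nontrivial.

(b) Call a matrix even if it commutes with $\Gamma$, and odd if it anticommutes with $\Gamma$. Along the path, $T_\pm$ exchange even and odd functions. Both kernels in (2) consist of even functions. Hence $T_-$, as an operator from even to odd functions, has index $1$.

(c) Let $M\mapsto M^\sharp$ be the linear anti-automorphism of the matrix algebra with $\alpha_j^\sharp=-\alpha_j$. It is a trace-preserving involution, and $\Gamma^\sharp=(-1)^{n/2}\Gamma=-\Gamma$. Consider the nondegenerate bilinear form
$$\omega(\Psi_1,\Psi_2)=\int\operatorname{tr}(\Psi_1^\sharp\Psi_2\Gamma)\,dx.$$
Applying $\sharp$ under the trace shows that $\omega$ is skew-symmetric.

The operator $D$ is symmetric with respect to $\omega$, because the sign from $\alpha_j^\sharp$ cancels the sign from integration by parts. Multiplication by $V$ is symmetric. So is right multiplication by $\Phi$, since
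$$\operatorname{tr}\bigl((\Psi_1\Phi)^\sharp\Psi_2\Gamma\bigr)=-\operatorname{tr}(\Psi_1^\sharp\Psi_2\Gamma\Phi)=\operatorname{tr}(\Psi_1^\sharp\Psi_2\Phi\Gamma).$$
Thus $T_-$ is $\omega$-symmetric along the path, and by (2) it has index $0$. Lemma 4 of the Appendix shows that $\dim\ker T_-$ stays odd. $\Box$

**Proof of Theorem 1.** Place the centre of $B$ at the origin and replace $Q$ by zero outside $B$. This changes neither admissibility nor $\mu(Q,B)$.

Fix $R_1<R$. The Dirichlet ground state of the ball of radius $R_1$ is
$$\phi(r)=\prod_k(1-r^2/r_k^2),$$
where $R_1=r_1<r_2<\dots$ are the rescaled positive zeros of the Bessel function $J_{n/2-1}$. Hence $h_0=-\phi'/\phi=\sum_k2r/(r_k^2-r^2)$ increases from $0$ to $\infty$ on $[0,R_1)$.

For large $L$ define $\rho$ by $h_0(\rho)=L$. Put $h=h_0$ on $[0,\rho]$ and $h=L$ beyond $\rho$. Then
$$q=\Delta\phi/\phi=-j_n^2/R_1^2\quad(r<\rho),\qquad q\ge L^2-(n-1)L/\rho\ge L^2/2\quad(r>\rho).$$
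By Lemma 1 there is $\Psi\in\ker T_-$ with $\|\Psi\|=1$, and (1) gives
$$\|H\Psi\|^2+\frac{L^2}2\int_{r>\rho}|\Psi|^2dx\le\frac{j_n^2}{R_1^2}.$$

Take $\chi\in C_0^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ for $r\le R_1$. With $C$ independent of $L$,
$$\|H(\chi\Psi)\|\le j_n/R_1+C/L,\qquad\|\chi\Psi\|\ge1-C/L.$$
Each column of $\chi\Psi$ is a $W_2^1$-limit of functions in $C_0^\infty(B)$, so $\mu(Q,B)\|\chi\Psi\|\le\|H(\chi\Psi)\|$. Let $L\to\infty$ and then $R_1\to R$.

For $Q=0$ equality follows from $\|Du\|=\|\nabla u\|$. $\Box$

## 3. Localization principle and absence of gaps

**Proof of Lemma 2.** By the spectral theorem, $d$ is the minimum of $\liminf\|Hu_k\|$ over normalized sequences $u_k\in\mathscr D(H)$ that converge weakly to zero. Normalized functions supported in balls that go to infinity form such a sequence. Hence $d\le\mu_R$.

Conversely, let $d<\infty$ and choose such a sequence with $\|Hu_k\|\to d$. By Statement 1 and Rellich's theorem, $u_k\to0$ in $L_{2,loc}$. Take a real $\phi\in C_0^\infty(B(0,R))$ with $\|\phi\|=1$, and put $\phi_y=\phi(\cdot-y)$. We have $H(\phi_yu)=\phi_yHu-i(\alpha\cdot\nabla\phi_y)u$ and $\int\phi\nabla\phi=0$. Therefore
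$$\|Hu_k\|^2+\|\nabla\phi\|^2=\int\|H(\phi_yu_k)\|^2dy\ge\int\mu(Q,B(y,R))^2\,\|\phi_yu_k\|^2dy.$$
The probability measures $\|\phi_yu_k\|^2dy$ give vanishing mass to each compact set as $k\to\infty$. So $d^2+\|\nabla\phi\|^2\ge\mu_R^2$, and it remains to minimize over $\phi$. $\Box$

**Proof of Theorem 2 and of the first part of Theorem 3.** For admissible $Q$, Lemma 2 and Theorem 1 give $d\le j_n/R$ for every $R$. Hence $0\in\sigma_{ess}(H)$.

A magnetic potential is admissible in every dimension. In cases (a) and (c) the potential $Q-\lambda$ is admissible for every real $\lambda$, so $\sigma_{ess}(H)=\mathbb R$. $\Box$

## 4. Minimal conductivity

In this section $n=2$. We put $z=x_1+ix_2$ and $\zeta=z/|z|=e^{i\theta}$, and choose a basis in which $\alpha\cdot x=\left(\begin{smallmatrix}0&\bar z\\z&0\end{smallmatrix}\right)$.

For $k\in\mathbb Z^2$ let $\chi_k$ be the indicator of $k+[0,1)^2$. We write $A\in\mathcal L_r$ if
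$$\|\chi_kA\chi_l\|_{S_r}\le Ce^{-c|k-l|},$$
with the operator norm for $r=\infty$. Bounded multiplication operators lie in $\mathcal L_\infty$. By Hölder's inequality, $\mathcal L_r\mathcal L_s\subset\mathcal L_t$ when $1/t=1/r+1/s\le1$.

The resolvent $G=(D+V-E-i\eta)^{-1}$ and its adjoint lie in $\mathcal L_4$, with constants depending only on $\eta$ and a bound for $|V-E|$. Indeed, for $\phi(x)=\frac\eta2\min(|x-l|,|k-l|)$ the operator
$$e^\phi Ge^{-\phi}=(D+V-E-i\eta+i\alpha\cdot\nabla\phi)^{-1}$$
has norm at most $2/\eta$. It is therefore bounded from $L_2$ to $W_2^1$ uniformly in $k,l$, and $\chi_k(1-\Delta)^{-1/2}\in S_4$.

**Proof of Theorem 4.** Absorb $E$ into $V$ and place the centre of $B$ at the origin. The Cayley transform $U=1+2i\eta G$ is unitary, and $U^*G=G^*$.

Let $\mathcal F$ be the set of bounded measurable complex functions that are $C^1$ outside a compact set, with gradient tending to zero at infinity. For $g\in\mathcal F$ put
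$$Z_g=\tfrac12(g+U^*gU)=g+K_g,\qquad K_g=i\eta\,U^*[g,G].$$
For Lipschitz $g$ we have $[g,G]=G[H,g]G$, and hence
$$K_g=\eta\,G^*(\alpha\cdot\nabla g)G.\tag{3}$$
Every $g\in\mathcal F$ is the sum of a compactly supported function and a Lipschitz function in $\mathcal F$. So $K_g$ is compact.

The operators $Z_g-K_g=g$ and $Z_g+K_g=U^*gU$ are normal. Adding their self-commutators gives
$$[Z_g,Z_g^*]=[K_g^*,K_g].\tag{4}$$

For a bounded operator $Z$ put
$$\tau(Z)=\sup_\Pi\operatorname{tr}\Pi[Z,Z^*]\Pi,$$
where $\Pi$ runs over the orthogonal projections of finite rank. Let $f=z$ in $B$ and $f=R\zeta$ outside $B$. We estimate $\tau(Z_f)$ from both sides.

*Step 1. The dimension of $\ker Z_\zeta$ is odd.* Apply Lemma 1 with $h\equiv\eta$. For the columns of $\Psi$, the equation $T_-\Psi=0$ reads
$$H\psi_1=i\eta\zeta\psi_2,\qquad H\psi_2=i\eta\bar\zeta\psi_1.\tag{5}$$
It implies $(H-i\eta)\psi_1=-\zeta(H-i\eta)\psi_2$. So every solution has the form $\psi_2=Gu$, $\psi_1=-G\zeta u$ with a unique $u\in L_2$.

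Since $2i\eta G=U-1$ and $2HG=U+1$, for such a pair each equation in (5) is equivalent to $(U\zeta+\zeta U)u=0$. This means $Z_\zeta u=0$. Thus $\ker Z_\zeta$ is isomorphic to $\ker T_-$, whose dimension is odd.

*Step 2. A disc of eigenvalues.* For $0<\delta<1$ let $f_\delta=f$ outside $B$. For $x\in B$ let $f_\delta(x)\in\mathbb C$ be the centre of the square of the grid $\delta\mathbb Z^2$ that contains $x$. Let $\Omega$ be the disc $\{|a|<R\}$ with these finitely many nonzero values removed. We claim that every $a\in\Omega$ is an eigenvalue of $Z_{f_\delta}$.

The antiunitary map $\Theta(u_1,u_2)=(\bar u_2,-\bar u_1)$ commutes with $H$, and $\Theta^2=-1$. Hence $\Theta U=U^*\Theta$. The antiunitary map $J=U^*\Theta$ therefore satisfies
$$J^2=-1,\qquad JZ_g=Z_g^*J.$$
Take the scalar product linear in its first argument. Then $\omega(u,v)=(v,Ju)$ is a nondegenerate skew-symmetric bilinear form, and every $Z_g$ is $\omega$-symmetric.

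Write $f_\delta-a=\zeta e^{\ell}$, with $\ell$ bounded and equal to the principal value of $\log(R-a\bar\zeta)$ outside $B$. The functions $g_s=\zeta e^{s\ell}$, $0\le s\le1$, lie in $\mathcal F$ and have bounded inverses. So $Z_{g_s}$ is a norm continuous path of Fredholm operators of index $0$ from $Z_\zeta$ to $Z_{f_\delta}-a$. Step 1 and Lemma 4 prove the claim.

Lemma 5 of the Appendix now gives $\tau(Z_{f_\delta})\ge R^2$.

*Step 3. The limit $\delta\to0$.* The function $g=f_\delta-f$ is supported in $\overline B$ and satisfies $|g|\le\delta$. Its total variation is at most a constant $C_R$ independent of $\delta$. Hence
$$\|g(\cdot+v)-g\|^2\le C_R\,\delta|v|.$$
Write $G=G^0-GVG^0$, where $G^0=(D-i\eta)^{-1}$. The kernel of $G^0$ is bounded by $C|x-x'|^{-1}e^{-c|x-x'|}$, and $GVG^0\in\mathcal L_2$. It follows that
$$\|\chi_k[g,G]\chi_l\|_{S_2}\le C_R\sqrt\delta\,e^{-c|k-l|}.$$
This block vanishes unless one of the two squares meets $B$. Since $U^*\in\mathcal L_\infty$,
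$$\sum_{k,l}\|\chi_k(K_{f_\delta}-K_f)\chi_l\|_{S_2}\le C_R\sqrt\delta.$$

By (3), $K_f\in\mathcal L_2$. Therefore $[K_{f_\delta}^*,K_{f_\delta}]-[K_f^*,K_f]\to0$ in trace norm. By (4) and Step 2,
$$\tau(Z_f)\ge R^2.\tag{6}$$

*Step 4. The upper bound.* From here on the constants do not depend on $R$. Write $m=\alpha\cdot\nabla f=m_0+m_1$, where
$$m_0=(\alpha_1+i\alpha_2)1_B,\qquad m_1=i\zeta b,\qquad b=R\,(\alpha\cdot\nabla\theta)\,1_{\mathbb R^2\setminus B}.$$
The matrix $b$ is Hermitian, and $|b(x)|\le CR/|x|$. By (3),
$$[K_f^*,K_f]=\eta^2G^*\bigl(m^*GG^*m-m\,GG^*m^*\bigr)G.\tag{7}$$
Split the middle factor $GG^*\in\mathcal L_2$ into the blocks $\chi_kGG^*\chi_l$. The adjacent factors $G^*\chi_k$ and $\chi_lG$ are bounded in $S_4$.

Consider a term of (7) containing both $m_0$ and $m_1$. Each block contributes at most $Ce^{-c|k-l|}$ to the trace norm. It contributes only if one square meets $B$ and the other meets its complement. The sum is at most $CR$.

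The terms containing only $m_1$ add up to
$$\eta^2G^*b\,\bigl(\bar\zeta\,GG^*\zeta-\zeta\,GG^*\bar\zeta\bigr)\,b\,G.$$
On the squares $k$ and $l$, the function $\zeta$ differs from a single unimodular constant by at most $C(1+|k-l|)/(1+|k|)$. For constant $\zeta$ the bracket vanishes. So the trace norm of these terms is at most
$$C\sum_{1+|k|\ge cR}\ \sum_l\frac{R^2\,e^{-c|k-l|}}{(1+|k|)^2(1+|l|)}\le CR.$$

The terms containing only $m_0$ equal $A^*A-AA^*$, where $A=\eta G^*m_0G$. Since $AA^*\ge0$, relations (4) and (6) give
$$R^2\le\|A\|_{S_2}^2+CR.\tag{8}$$

Formula (3) also holds for $g=z$. Thus
$$A-K_z1_B=\eta\,G^*(\alpha_1+i\alpha_2)[1_B,G].$$
Multiplied on the right by $\chi_l$, this operator has $S_2$ norm at most $Ce^{-c\operatorname{dist}(l,\partial B)}$. Summing the squares gives $\|A-K_z1_B\|_{S_2}^2\le CR$. By (8), $\|K_z1_B\|_{S_2}\ge R-C\sqrt R$. On the other hand,
$$\|K_z1_B\|_{S_2}^2=\eta^2\|[z,G]1_B\|_{S_2}^2=\pi R^2\varkappa_B.$$
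This proves the first assertion.

For stationary $V$, cover $B$ by $\pi R^2+O(R)$ lattice squares, take expectations and let $R\to\infty$.

For $V\equiv E$ the symbol of $[z,G]$ has squared matrix norm $4(|\xi|^2+\eta^2)^{-2}$. By Plancherel's theorem,
$$\varkappa_\Lambda=\frac{\eta^2}{4\pi^2}\int_{\mathbb R^2}\frac{4\,d\xi}{(|\xi|^2+\eta^2)^2}=\frac1\pi.\qquad\Box$$

**Proof of Theorem 5.** Put $\eta=1/T$. By Plancherel's theorem in $t$, the expression under the lower limit equals
$$\frac1\pi\int_{\mathbb R}\eta^2\,\mathbb E\|zG\varphi(H)\chi_0\|_{S_2}^2\,dE.\tag{9}$$
Restrict $E$ to a compact interval $I'$ in the interior of $I$, and let $\eta\le1$. With $g(\lambda)=(1-\varphi(\lambda))/(\lambda-E-i\eta)$ we have
$$zG\varphi(H)\chi_0=[z,G]\chi_0-[z,g(H)]\chi_0+G\varphi(H)z\chi_0.\tag{10}$$

To estimate the second term, put $G_1=(H-i)^{-1}$ and write $g(H)=G_1+g_1(H)G_1^2$. The function $g_1$ is a constant plus a function in $W_2^2(\mathbb R)$, both bounded uniformly in $E$ and $\eta$. Since $\|[x_j,e^{itH}]\|\le|t|$, Fourier inversion shows that $g_1(H)$ and $[z,g_1(H)]$ are uniformly bounded. The operators $G_1^2$, $[z,G_1]$ and $[z,G_1^2]$ lie in $\mathcal L_2$. Hence $\|[z,g(H)]\chi_0\|_{S_2}\le C$.

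For the third term, the spectral theorem gives
$$\int_{\mathbb R}\eta^2\|G\varphi(H)z\chi_0\|_{S_2}^2dE=\pi\eta\,\|\varphi(H)z\chi_0\|_{S_2}^2\le C\eta.$$

For the first term, Theorem 4 gives $\eta^2\,\mathbb E\|[z,G]\chi_0\|_{S_2}^2\ge1/\pi$. By (10) and Minkowski's inequality, the lower limit of (9) is at least $|I'|/\pi^2$. Now let $I'$ exhaust the interior of $I$. $\Box$

## 5. Dimensions divisible by four, counterexamples

When $4\mid n$, rapidly oscillating electric potentials can imitate a mass term.

**Lemma 3.** *Let $4\mid n$. There are finitely many real trigonometric polynomials $W_s$ and Hermitian matrices $M_s$, with $\sum_sM_s=\Gamma$, that have the following property. Let $Q$ be a smooth potential and let $b\in C_0^\infty$ be real. Then, as $\varepsilon\to0$,*
$$D+Q+\varepsilon^{-n}b(x)\,W_s(x/\varepsilon^{n+1})\ \longrightarrow\ D+Q+b^{n+1}M_s$$
*in the norm resolvent sense. The same holds for $b\equiv1$ if $Q$ is bounded.*

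**Proof.** Let $\xi_1,\dots,\xi_n$ be a basis of $\mathbb R^n$, to be chosen below, and put $\xi_0=\xi_{n+1}=0$. Define
$$e_j=\xi_{j+1}-\xi_j\quad(0\le j\le n),\qquad W(y)=\sum_{j=0}^n2\cos(e_j\cdot y).$$
Up to a factor, the only linear relation between the $e_j$ is $\sum e_j=0$.

On trigonometric polynomials, let $D^{-1}$ annihilate constants and multiply the coefficient of $e^{i\xi\cdot y}$ on the left by $\alpha\cdot\xi/|\xi|^2$. Put $F_0=I$ and $F_r=-D^{-1}(WF_{r-1})$. Then $DF_r+WF_{r-1}$ is the mean value of $WF_{r-1}$, which equals
$$(-1)^{r-1}\sum\frac{\alpha\cdot P_{r-1}}{|P_{r-1}|^2}\cdots\frac{\alpha\cdot P_1}{|P_1|^2}.\tag{11}$$
The sum runs over closed paths $0,P_1,\dots,P_{r-1},0$ with steps $\pm e_j$ and all $P_i\ne0$.

For even $r$, the paths $P$ and $-P$ cancel. For odd $r$, a closed path uses every $e_j$ with the same odd net multiplicity, so $r\ge n+1$. Hence (11) vanishes for $r\le n$.

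For $r=n+1$ denote (11) by $M$. Reversing the paths shows that $M$ is Hermitian. The paths are now $\pm P^\pi$, where $\pi$ is a permutation of $\{0,\dots,n\}$ and
$$P_i^\pi=e_{\pi(0)}+\dots+e_{\pi(i-1)}.$$
The coefficient of $\alpha_1\cdots\alpha_n$ in $(\alpha\cdot P_n^\pi)\cdots(\alpha\cdot P_1^\pi)$ is
$$\det(P_n^\pi,\dots,P_1^\pi)=\operatorname{sgn}\pi\cdot\det(\xi_n,\dots,\xi_1).$$
So its coefficient in $M$ is a nonzero real multiple of
$$\Sigma=\sum_\pi\operatorname{sgn}\pi\prod_{i=1}^n|P_i^\pi|^{-2}.$$

We show that $\Sigma\ne0$ for some basis. The sum $\Sigma$ is a rational function of the Gram matrix $\gamma_{kl}=\xi_k\cdot\xi_l$. Positive definite matrices form an open set, so it suffices to show that this rational function is not identically zero.

For a proper nonempty subset $Y\subset\{0,\dots,n\}$,
$$\sum_{j\in Y}e_j=\sum_{l=1}^n\bigl(1_Y(l-1)-1_Y(l)\bigr)\xi_l.$$
Put all $\gamma_{ll}=t$, fix generic off-diagonal entries, and let $t\to0$. If $Y$ is an initial or final segment, the formal squared length of this vector is $t$. Otherwise the vector has at least two nonzero coordinates, and its squared length has a nonzero limit.

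Only the identity and the order-reversing permutation produce such segments at every step. Therefore
$$t^n\Sigma\to1+(-1)^{n(n+1)/2}=2.$$
Fix a basis with $\Sigma\ne0$.

For $s\in\{\pm1\}^n$ and real $\lambda$ put
$$W_s(y)=\lambda\,s_1\cdots s_n\,W(s_1y_1,\dots,s_ny_n).$$
The same recursion applies to $W_s$, and its first $n$ mean values vanish. The next one, $M_s$, is obtained from $M$ by substituting $s_j\alpha_j$ for $\alpha_j$ and multiplying by $\lambda^{n+1}s_1\cdots s_n$. Summation over $s$ removes every monomial except $\alpha_1\cdots\alpha_n=\pm\Gamma$. Since $n+1$ is odd, a suitable real $\lambda$ gives $\sum_sM_s=\Gamma$.

It remains to prove convergence. Let $F_r$ now be built from $W_s$. Denote the oscillating potential in the lemma by $V_\varepsilon$, and the two operators by $H_\varepsilon$ and $H_0$. Put
$$F(x)=\sum_{r=0}^{n+1}(\varepsilon b(x))^rF_r(x/\varepsilon^{n+1}).$$
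The recursion gives
$$F=I+O(\varepsilon),\qquad(D+V_\varepsilon)F=b^{n+1}M_s+O(\varepsilon).$$
The errors are uniform and are supported in $\operatorname{supp}b$. Hence for $u\in C_0^\infty$
$$|(H_\varepsilon-i)(Fu)-(H_0-i)u|\le C\varepsilon\,(|u|+|\nabla u|)\,1_{\operatorname{supp}b}.$$
By Statement 1, the norm of the right side is at most $C\varepsilon\|(H_0-i)u\|$. Applying $(H_\varepsilon-i)^{-1}$ and using the density of $(H_0-i)C_0^\infty$, we obtain
$$\|(H_\varepsilon-i)^{-1}-(H_0-i)^{-1}\|\le C\varepsilon.\qquad\Box$$

**Proof of the second part of Theorem 3.** Since $(D+\Gamma)^2=1-\Delta$, we have $\|(D+\Gamma-i)^{-1}\|=1/\sqrt2$. Use Lemma 3 with $b\equiv1$ to replace the summands of $\Gamma=\sum M_s$ by electric potentials, one at a time. If each replacement changes the resolvent little enough, the result is a real trigonometric polynomial $V$ with $\|(D+V-i)^{-1}\|<1$. Hence $0\notin\sigma(D+V)$.

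For the second example let $m=(1+|x|^2)^{1/2}$. For $u\in C_0^\infty$,
$$\|(D+m\Gamma)u\|^2\ge\int(m^2-|\nabla m|)|u|^2dx\ge\int|x|^2|u|^2dx.$$
By Lemma 2, $D+m\Gamma$ has compact resolvent.

Write $m=\sum_kb_k^{n+1}$ with real $b_k\in C_0^\infty$ whose supports are locally finite. Enumerate the terms $b_k^{n+1}M_s$ of $m\Gamma$. Using Lemma 3, replace them in turn by electric potentials, so that the $j$-th replacement changes the resolvent at $i$ by less than $2^{-j}$.

Each intermediate operator differs from $D+m\Gamma$ by a bounded potential, so its resolvent is compact. These resolvents converge in norm to a compact operator $\mathcal R$. On every compact set the potentials eventually coincide with one smooth real scalar function $V$. Hence $\mathcal R(D+V-i)u=u$ for $u\in C_0^\infty$. By Statement 1, $\mathcal R=(D+V-i)^{-1}$. $\Box$

## 6. Appendix

**Proof of Statement 1.** By Sobolev's inequality and Rellich's theorem, multiplication by a compactly supported $L_p$ function is compact from $W_2^1$ to $L_2$. So if $Q$ is bounded outside a compact set, the Kato–Rellich theorem makes $D+Q$ self-adjoint on $W_2^1$, with core $C_0^\infty$.

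For general $Q$, let $u$ lie in the domain of the adjoint operator, and let $\chi\in C_0^\infty$. Then $\chi u$ lies in the domain of the adjoint of $D+Q1_{\operatorname{supp}\chi}$. Hence $\chi u\in W_2^1$, with norm bounded by a constant times the graph norm of $u$. In particular $\chi u$ lies in the domain of the closure. If $\chi=1$ near the origin, then $\chi(x/k)u\to u$ in the graph norm as $k\to\infty$. $\Box$

The next lemma is the standard invariance of the mod 2 index [1, 18], in the form we need.

**Lemma 4.** *Let $\mathcal E\subset\mathcal H$ be Hilbert spaces with continuous embedding. Let $\omega$ be a bounded nondegenerate skew-symmetric bilinear form on $\mathcal H$. Let $T_s:\mathcal E\to\mathcal H$ be a norm continuous path of Fredholm operators of index $0$ with $\omega(T_su,v)=\omega(u,T_sv)$. Then the parity of $\dim\ker T_s$ is constant.*

**Proof.** It suffices to work near $s=0$. Let $\mathcal K=\ker T_0$, and let $\mathcal K'$ be a complement of the range of $T_0$. These spaces have equal dimension, and $\mathcal K$ is $\omega$-orthogonal to the range. So $\omega$ pairs $\mathcal K'$ and $\mathcal K$ nondegenerately. Hence $\mathcal E=\mathcal K\dotplus\mathcal Y$, where $\mathcal Y=\{u\in\mathcal E:\omega(\mathcal K',u)=0\}$.

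For small $s$, the operator $T_s$ induces an isomorphism $\mathcal Y\to\mathcal H/\mathcal K'$. Thus for each $u\in\mathcal K$ there is a unique $u_s\in u+\mathcal Y$ with $T_su_s\in\mathcal K'$. Every element of $\ker T_s$ has this form.

The form $(u,v)\mapsto\omega(T_su_s,v)=\omega(T_su_s,v_s)$ on $\mathcal K$ is skew-symmetric, so its rank is even. Its null space is $\{u:T_su_s=0\}$, which is isomorphic to $\ker T_s$. $\Box$

**Lemma 5.** *Let $\Omega$ be the disc $\{|a|<R\}$ with finitely many nonzero points $a_1,\dots,a_L$ removed. Let $Z=Z_0+K$, where $Z_0$ is bounded and $K$ is compact. Suppose that for every $a\in\Omega$ the operator $Z_0-a$ is invertible and $a$ is an eigenvalue of $Z$. Then $\tau(Z)\ge R^2$.*

**Proof.** Put $P(a)=\prod_l(1-a/a_l)$ and $C_1=\max_{|a|\le R}|P(a)|$. Fix $k\in\mathbb N$ and $r<R$ with all $|a_l|<r$. Remove small disjoint open discs around the $a_l$ from $\{|a|\le r\}$. If they are small enough, the remaining compact set $\Omega'$ is connected, contains $0$ in its interior, and
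$$|P(a)a^{-k}|\le C_1r^{-k}\quad\text{on }\partial\Omega'.\tag{12}$$

We first construct a holomorphic eigenvector. Write $K=K_1+K_2$, where $K_2$ has finite rank and $K_1$ is so small that $Z_0+K_1-a$ is invertible on a connected neighbourhood of $\Omega'$. The eigenvectors of $Z$ with eigenvalue $a$ are the vectors $(Z_0+K_1-a)^{-1}v$, where $v\ne0$ lies in the range of $K_2$ and
$$v+K_2(Z_0+K_1-a)^{-1}v=0.$$
This finite linear system is holomorphic in $a$ and singular for every $a$. Cramer's rule, applied to a largest minor that is not identically zero, gives a holomorphic solution $v\not\equiv0$.

After dividing by a power of $a$, we obtain a holomorphic $\psi(a)$ with $Z\psi(a)=a\psi(a)$ and $\psi(0)\ne0$. Its Taylor coefficients at $0$ satisfy $Z\psi_0=0$ and $Z\psi_{m+1}=\psi_m$, so they are linearly independent.

Let $\Pi_m$ be the orthogonal projection onto the span of $\psi_0,\dots,\psi_m$, with $\Pi_{-1}=0$. Write $(1-\Pi_{m-1})\psi_m=d_mu_m$, where $d_m>0$ and $\|u_m\|=1$. The range of $\Pi_m$ is invariant under $Z$, and $(Zu_{m+1},u_m)=d_m/d_{m+1}$. Therefore
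$$\tau(Z)\ge\operatorname{tr}\Pi_m[Z,Z^*]\Pi_m=\|(1-\Pi_m)Z^*\Pi_m\|_{S_2}^2\ge(d_m/d_{m+1})^2.$$
We may assume that $\tau(Z)$ is finite. Then $d_m\ge d_0\,\tau(Z)^{-m/2}$.

Now let $m=kj$. Since $P(0)=1$, the vector
$$\frac1{2\pi i}\oint_{\partial\Omega'}\psi(a)P(a)^ja^{-m-1}\,da$$
equals $\psi_m$ plus a linear combination of $\psi_0,\dots,\psi_{m-1}$. By (12), $d_{kj}\le C(C_1r^{-k})^j$ with $C$ independent of $j$.

Comparing the two bounds as $j\to\infty$ gives $\tau(Z)^{1/2}\ge r\,C_1^{-1/k}$. Let $k\to\infty$ and $r\to R$. $\Box$
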